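\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\mM}{{\mathfrak M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ba}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\di}{\mathrm{disc}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
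\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\title[Sobolev bounds for the spectral side]{Sobolev bounds for the spectral side of the Arthur trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Q$ and $d=\dim G(\R)^1$. The spectral side of the trace formula is known to converge absolutely if all derivatives of the test function are integrable. For every $G$ we bound it in the trace norm by an explicit Sobolev norm, with polynomial dependence on the level. If absolute values are taken after the integration, $d+1$ derivatives suffice and the bound is linear in the index of the congruence subgroup. For $\GL_n$ the same is true in the trace norm. The linear dependence is optimal, and $d-1$ derivatives do not suffice. We also obtain the sharp Weyl upper bound for the whole discrete spectrum of every $G$.
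\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a connected reductive group over $\Q$ and let $\A$ be the ring of ad\`eles of $\Q$. Groups over number fields are included by restriction of scalars. Fix a minimal Levi subgroup $M_0$ and a maximal compact subgroup $\K=K_\infty K_f$ of $G(\A)$ which is admissible relative to $M_0$. Arthur's trace formula gives a geometric and a spectral expansion of a distribution $J$ on $G(\A)^1$. We ask how many derivatives of the test function are needed for the absolute convergence of the spectral expansion, and how the resulting bound depends on the level.

We first recall the expansion. Consider the finitely many quadruples $\omega=(M,L,P,w)$, where $M_0\subset M\subset L$ are Levi subgroups, $P$ is a parabolic subgroup with Levi component $M$, and $w\in W^L(\af_M)_{\rm reg}$. For $\pi\in\Pi_{\di}(M(\A)^1)$ let $\rho_\pi(P,\lambda)$ be the induced representation on the completion of the space $\cA^2_\pi(P)$ of automorphic forms. Let $\mM_L(P,\lambda)$ be the generalized logarithmic derivative attached to the $(G,M)$-family of intertwining operators $M_{Q|P}(\lambda)^{-1}M_{Q|P}(\lambda+\Lambda)$. Put
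$$T_{\omega,\pi}(\lambda,f)=\mM_L(P,\lambda)M_{P|P}(w,\lambda)\rho_\pi(P,\lambda,f),\qquad \lambda\in i(\af_L^G)^*.$$
By \cite{A2} and \cite{FLM1} there are constants $a_\omega>0$ such that\footnote{The middle factor is often written $M_{P|P}(w,0)$. The two agree if $P$ is contained in a parabolic subgroup with Levi component $L$. Our bounds for the trace norm only use that this factor is unitary and commutes with $\K$, so they hold for both.}
\begin{equation}\label{0.1}
J(f)=\sum_\omega a_\omega\sum_\pi\int_{i(\af_L^G)^*}\tr T_{\omega,\pi}(\lambda,f)\,d\lambda .
\end{equation}
The term with $M=G$ is the trace of the operator $R_{\di}(f)$ on the discrete spectrum. We denote the trace norm by $\norm{\cdot}_{\tr}$ and set
$$\norm{J}(f)=\sum_{\omega,\pi}\int\norm{T_{\omega,\pi}(\lambda,f)}_{\tr}\,d\lambda,\qquad
|J|(f)=\sum_{\omega,\pi}\Big|\int\tr T_{\omega,\pi}(\lambda,f)\,d\lambda\Big|.$$

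Let $K(N)\subset K_f$ be the principal congruence subgroup of level $N$ and let $V_N=[K_f:K(N)]$. Let $\cC_N$ be the space of smooth right $K(N)$-invariant functions on $G(\A)^1$ all of whose left invariant derivatives are integrable. Building on \cite{Mu2}, M\"uller and Speh \cite{MS} proved that $\norm{J}(f)<\infty$ for $G=\GL_n$ and rapidly decreasing $f$. Finis, Lapid and M\"uller \cite{FLM1} proved that $\norm J$ is a continuous seminorm on $\cC_N$ for every $G$, and M\"uller and Wakatsuki \cite{MWa} have treated the twisted case. The theorems of \cite{MS} and \cite{FLM1} specify neither the number of derivatives nor the dependence on $N$.

Estimates uniform in $N$ were derived in \cite{FLM2} from a local hypothesis (BD) and a global hypothesis (TWN). The first is now a theorem \cite{FL3}, \cite{GLMS}. The second, and its strong form (TWN+), have been verified by means of $L$-functions and functoriality, for inner forms of $\GL_n$ and $\operatorname{SL}_n$, quasi-split classical groups and $G_2$ \cite{FL2}. To our knowledge they are open in general.

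Put
$$d=\dim G(\R)^1,\qquad d_0=\dim G(\R)^1/K_\infty,\qquad r=\dim\af_{M_0}^G.$$
Fix a height $\norm g\ge1$ on $G(\A)$. For integers $k,j\ge0$ let
$$\norm f_{k,j}=\sum_Z\int_{G(\A)^1}|(f*Z)(g)|\,(1+\log\norm g)^j\,dg,\qquad \norm f_k=\norm f_{k,0},$$
where $Z$ runs over a basis of the left invariant differential operators of order $\le k$ on $G(\R)^1$. Our main result is the following.

\begin{theo}\label{th0.1}
There is a constant $C$ such that the following holds for all $N\ge3$ and $f\in\cC_N$.

1) For every $G$,
$$\norm J(f)\le C\,V_N^{\,r+1}\norm f_{(r+1)d+1}.$$

2) For every $G$,
$$|J|(f)\le C\,V_N\norm f_{d+1,2r}\qquad\text{and}\qquad \norm{R_{\di}(f)}_{\tr}\le C\,V_N\norm f_{d+1}.$$

3) If $G$ is $\GL_n$ over a number field, or any other group with property {\rm(TWN+)}, then
$$\norm J(f)\le C\,V_N\norm f_{d+1}.$$
\end{theo}

The bounds for trace norms remain valid for non-smooth right $K(N)$-invariant $f$ for which the right hand side is finite. In 2) and 3) the factor $V_N$ cannot be replaced by $o(V_N)$, and $d+1$ cannot be replaced by $d-1$; see the example at the end of the paper. We do not claim that 1) is optimal.

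The proof also determines the best possible upper bound for the size of the discrete spectrum. Let $Y_N=G(\Q)\ba G(\A)^1/K_\infty K(N)$. An irreducible representation $\tau$ of $K_\infty$, of dimension $d_\tau$ and with Casimir eigenvalue $c_\tau\ge0$, defines a vector bundle with connection over $Y_N$. Let $\cN(X;N,\tau)$ be the number of eigenvalues $\le X^2$ of $\nabla^*\nabla+c_\tau$ on its square integrable sections, counted with multiplicity. Both cuspidal and residual eigenvalues are counted.

\begin{corollary}\label{c0.2}
For every $G$ we have $\cN(X;N,\tau)\le C\,V_Nd_\tau X^{d_0}$ for all $X\ge1$, $N\ge3$ and all $\tau$. Moreover,
$$\limsup_{X\to\infty}\frac{\cN(X;N,\tau)}{X^{d_0}}\le\frac{d_\tau\vol(Y_N)}{(4\pi)^{d_0/2}\,\Gamma(d_0/2+1)}.$$
\end{corollary}

For cusp forms the second inequality is due to Donnelly \cite{Do}. For the residual spectrum M\"uller \cite{Mu1} proved the general bound $O(X^{4d_0})$, and in \cite{Mu3} the bound $O(X^{d_0})$ is stated as an expectation. Ji \cite{Ji} obtained bounds of Weyl type for certain classes of spaces, and the groups treated in \cite{FL2} satisfy the Weyl law itself \cite{Mu3}. If $G$ is split and adjoint, the cuspidal spectrum satisfies the Weyl law by Lindenstrauss and Venkatesh \cite{LV} (by Maiti \cite{Ma} for non-trivial $\tau$). Corollary \ref{c0.2} then shows that the residual spectrum is $o(X^{d_0})$. This settles the remaining half of Sarnak's conjecture, as formulated in \cite{Mu3}, for these groups, which include $F_4$, $E_6$, $E_7$ and $E_8$.

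Let us describe the proof. The difficulty lies in the global normalizing factors $n_\beta(\pi,s)$ of the intertwining operators, which are indexed by the reduced roots $\beta$ of the split center of $M$. They enter \eqref{0.1} through the real functions
$$\theta_{\pi,\beta}(t)=-n_\beta'(\pi,it)/n_\beta(\pi,it).$$
Property (TWN+) is a logarithmic bound for the integral of $|\theta_{\pi,\beta}|$ over unit intervals. We do not prove it. Instead we show that $\theta_{\pi,\beta}$ is \emph{positive} up to an error of logarithmic size. Let $\Lambda_\pi$ be the size of $\pi_\infty$, as defined in \S1.2.

\begin{prop}\label{p0.3}
Let $\pi\in\Pi_{\di}(M(\A)^1)$ be such that $\cA^2_\pi(P)$ has a non-zero $K(N)$-fixed vector. For every $\beta$ there is a continuous function $\zeta_{\pi,\beta}\ge0$ on $\R$ such that
$$\Big|\int_\R\big(\theta_{\pi,\beta}(t)-\zeta_{\pi,\beta}(t)\big)g(t)\,dt\Big|\le C\log(N+\Lambda_\pi+|t_0|)\,\norm g_{C^2}$$
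for all $t_0\in\R$ and all $g\in C^2(\R)$ supported in $[t_0-1,t_0+1]$. The constant $C$ is independent of $\pi$ and $N$.
\end{prop}

The proof uses the Maass--Selberg relation and the convergence of the Euler product in a distant half-plane. It needs no functional equation of an $L$-function and no bound for the number of real poles. We insert the proposition into \eqref{0.1} for a test function of positive type. Every term is then either non-negative or controlled by a proper Levi subgroup. By induction, the geometric side bounds all non-negative terms at once. These include the discrete spectrum.

Several ingredients are borrowed. Counting eigenvalues and the scattering phase together is Selberg's method for hyperbolic surfaces \cite{Se}. Blaschke factorizations of determinants of rank one intertwining operators occur in \cite{Mu1}, \cite{Mu2}. The induction over Levi subgroups by means of the trace formula, and the use of Bernstein's inequality for the local operators, come from \cite{FLM1}, \cite{FLM2}. The preprint \cite{GLMS} is needed only at a finite set of primes depending on $G$. Without it, all results hold with constants that depend on the part of $N$ supported at these primes.

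Section 1 fixes the notation and recalls two formulas for $\mM_L(P,\lambda)$. Section 2 treats the local factors. Proposition \ref{p0.3} is proved in section 3, and the geometric side is estimated in section 4. Section 5 contains the induction and the proofs of Theorem \ref{th0.1} and Corollary \ref{c0.2}.

\section{Preliminaries}

\subsection{}
All Levi and parabolic subgroups are defined over $\Q$ and contain $M_0$. We write $\cP(M)$ for the set of parabolic subgroups $P=MU_P$ with Levi component $M$. We write $\Sigma_P\subset\Sigma_M$ for the sets of reduced roots of the split center of $M$ in $U_P$ and in $G$. For $F\subset\Sigma_M$ let $M_F\supset M$ be the Levi subgroup such that $\af_{M_F}$ is the common kernel of $F$, and put $M_\beta=M_{\{\beta\}}$.

Fix an embedding $G\subset\GL_h$ with $K_f=G(\A_f)\cap\GL_h(\widehat\Z)$. Then $K(N)$ is the kernel of reduction modulo $N$. Always $N\ge3$. We give each Levi subgroup $L$ the induced data, and mark objects attached to $L$ by a superscript. If $a_L=\dim\af_L^G$ and $u_L=\dim U_Q$ for $Q\in\cP(L)$, then
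\begin{equation}\label{1.1}
d_0^L=d_0-a_L-u_L .
\end{equation}
Unless stated otherwise, $C$ and the implied constants depend only on $G$ and the fixed choices. The letter $N_0$ denotes a sufficiently divisible fixed integer.

\subsection{}
Let $\Delta=-\sum Y_i^2$, where $Y_i$ is an orthonormal basis of the Lie algebra of $G(\R)^1$ for the inner product given by an invariant form and the Cartan involution. Let $\cA_\pi^\tau(P)$ be the space of $K(N)$-fixed vectors of $K_\infty$-type $\tau$ in $\cA^2_\pi(P)$, and let $\Pi_\tau$ be the orthogonal projection onto it. Its dimension $D_{\pi,\tau}$ is finite and independent of $P\in\cP(M)$.

Suppose that $D_{\pi,\tau}\ne0$, and let $c_\pi$ be the Casimir eigenvalue of $\rho_\pi(P,0)$. For $\lambda\in i(\af_M^G)^*$ the operator $\rho_\pi(P,\lambda,\Delta)$ acts on $\cA^\tau_\pi(P)$ by the scalar
\begin{equation}\label{1.2}
\mu_{\pi,\tau}+\norm\lambda^2,\qquad \mu_{\pi,\tau}=2c_\tau-c_\pi\ge\max(c_\tau,|c_\pi|).
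\end{equation}
The inequality holds because $c_\pi\le c_\tau$ by unitarity.

Let $\Lambda_\pi$ be the sum of the absolute value of the Casimir eigenvalue of $\pi_\infty$ and the least Casimir eigenvalue of a $K^M_\infty$-type of $\pi_\infty$. We use the following standard facts. If $D_{\pi,\tau}\neq0$, then $\Lambda_\pi\ll1+\mu_{\pi,\tau}$, and there is a type $\tau_0$ with $D_{\pi,\tau_0}\ne0$ and $\mu_{\pi,\tau_0}\ll1+\Lambda_\pi$. The norm of the infinitesimal character of $\pi_\infty$ is at most $(2+\Lambda_\pi)^C$. Finally,
\begin{equation}\label{1.3}
\sum_{c_\tau\le X^2}d_\tau^2\ll X^{d-d_0},\qquad X\ge1 .
\end{equation}

\begin{lem}\label{l1.1}
Let $M\subset L$. Then
$$\frac{D_{\pi,\tau}}{V_Nd_\tau}\ll N^{-u_L}\sum_{\tau'}[\tau:\tau']\,\frac{D^L_{\pi,\tau'}}{V^L_Nd_{\tau'}},$$
where $\tau'$ runs over the types of $K^L_\infty$. If $D_{\pi,\tau}\ne0$, then $\mu^L_{\pi,\tau'}\ll1+\mu_{\pi,\tau}$ for every non-zero term on the right.
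\end{lem}

\begin{proof}
Choose $P\subset Q\in\cP(L)$. As a $\K$-module, $\cA^2_\pi(P)$ is induced from the corresponding space for $L$. The number of double cosets $(K_f\cap Q)\ba K_f/K(N)$ is $V_N/[K_f\cap Q:K(N)\cap Q]$. The projection of $K(N)\cap Q$ to $L$ lies between $K^L(N)$ and $K^L(N/\gcd(N,N_0))$. Using the exponential map, we see that $[K_f\cap U_Q:K(N)\cap U_Q]\gg N^{u_L}$. So there are $O(V_NN^{-u_L}/V^L_N)$ double cosets, and each contributes at most the $K^L(N)$-fixed vectors. Now apply Frobenius reciprocity at the real place. The last assertion follows from \eqref{1.2}, since $c_{\tau'}\le c_\tau$ and $c^L_\pi=c_\pi+O(1)$.
\end{proof}

\subsection{}
We normalize the intertwining operators as in \cite{A4}, \cite{Mu2}. On $\cA^2_\pi(P)$ we have
$$M_{Q|P}(\lambda)=\prod_{\beta\in\Sigma_P\cap\Sigma_{\ov Q}}n_\beta(\pi,\lambda(\beta^\vee))\cdot R_{Q|P}(\pi,\lambda).$$
Here $R_{Q|P}$ is the tensor product of the normalized local operators and the identity on the multiplicity space. The meromorphic function $n_\beta(\pi,s)$ has absolute value one on $i\R$. For large $\Re s$ it is the product of the local normalizing factors $r_\beta(\pi_v,s)$. It does not change if $G$ is replaced by $M_\beta$. We scale $\beta^\vee$ so that all $p$-adic factors are rational in $p^{-s}$. For imaginary $\lambda$ we write $\lambda(\beta^\vee)=it_\beta(\lambda)$.

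We need two formulas, valid for $\lambda\in i(\af_L^G)^*$.

\noindent{\bf (F1)} By \cite{FLM1}, $\mM_L(P,\lambda)$ is a fixed finite linear combination of products of the following kind. Each product contains $a_L$ first derivatives of operators $M_{P_i'|P_i}$, where $P_i$ and $P_i'$ are adjacent along a root $\beta_i$. The $i$-th derivative depends only on $t_{\beta_i}(\lambda)$, and the $t_{\beta_i}$ are coordinates on $i(\af_L^G)^*$. The other factors are unitary intertwining operators. This identity is combinatorial. It holds equally for the normalized operators, and with $G$ replaced by a Levi subgroup containing $L$.

\noindent{\bf (F2)} We apply the splitting formula \cite[Corollary 7.4]{A3} to the product of the scalar and the normalized $(G,M)$-family, and evaluate the scalar family by \cite[\S7]{A2}. This expresses $\mM_L(P,\lambda)$ on $\cA^2_\pi(P)$ as a fixed finite linear combination of the operators
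\begin{equation}\label{1.4}
\prod_{\beta\in F_1}\theta_{\pi,\beta}(t_\beta(\lambda))\cdot M_{P_2|P}(\lambda)^{-1}\,\cR(\lambda)\,M_{P_2|P}(\lambda).
\end{equation}
Here $L_1,L_2\supset L$ satisfy $\af_L^G=\af_L^{L_1}\oplus\af_L^{L_2}$, and $F_1\subset\Sigma_P$ is a set of roots of $L_1$ whose coroots project to a basis of $\af_L^{L_1}$. The operator $\cR(\lambda)=\cR_L^{Q_2}(P_2,\pi,\lambda)$ is the generalized logarithmic derivative of the normalized operators relative to a certain $Q_2\in\cP(L_2)$. We have chosen the base point $P_2\in\cP(M)$ inside a member of $\cP(L)$ which is contained in $Q_2$. Then $\cR(\lambda)$ is induced from $L_2$, so it depends only on the restriction of $\lambda$ to $\af_L^{L_2}$. If $L_1=G$, then $\cR=1$ and the coefficient of \eqref{1.4} is the covolume of the lattice spanned by the projected coroots. In particular it is positive.

\section{Local factors of the intertwining operators}

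Let $P,P'\in\cP(M)$ be adjacent along $\beta\in\Sigma_P$, and suppose that $D_{\pi,\tau}\ne0$. Let $S$ consist of $\infty$ and the primes dividing $N_0N$. Denote by $R_v(s)$ the normalized local operator on the $K(N)_v$-fixed vectors if $v<\infty$, and on the vectors of type $\tau$ if $v=\infty$. It is unitary on $i\R$, and constant if $v\notin S$. We recall three facts.

\noindent{\bf (a)} For every prime $p$,
$$r_\beta(\pi_p,s)=c_p\prod_{j}(1-\alpha_jp^{-s})^{\pm1},$$
with at most $C$ factors and $|\alpha_j|\le p^C$. For $p\notin S$ this is the Gindikin--Karpelevich factor, and $c_p=1$. See \cite{Mu2} and \cite[\S2]{MS}.

\noindent{\bf (b)} Up to a constant of absolute value $\asymp1$, $r_\beta(\pi_\infty,s)$ is a product of at most $C$ factors $\Gamma(a_js+b_j)/\Gamma(a_js+b_j+\frac12)$. The $a_j>0$ lie in a fixed finite set, $\Re b_j\ge-C$ and $|b_j|\le(2+\Lambda_\pi)^C$. See \cite[\S3]{A4}.

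The bounds for $|\alpha_j|$ and $\Re b_j$ hold because the real Langlands parameters of unitary representations are bounded.

\noindent{\bf (c)} For $p\in S$ the matrix coefficients of $R_p(s)$ are rational functions of $z=p^{-s}$ of degree at most $C(1+v_p(N))$. In view of (a) this is property (BD), proved in \cite{FL3} and \cite[Corollary 1.6]{GLMS}. Considering a generic matrix coefficient, we see that all poles lie in one multiset $\cZ_p\subset\C\cup\{\infty\}$ of that size. The matrix coefficients of $R_\infty(s)$ are rational in $s$. Their poles lie in a multiset $\cZ_\infty$ which is a union of at most $C$ arithmetic progressions with real differences $\ge1/C$, contained in the strip $|\Re s|\le C(1+c_\tau)$. This is proved in Lapid's appendix to \cite{MS}.

Fix a large constant $A$. For a meromorphic function $\Phi\neq0$ put
$$\theta[\Phi](x,t)=-\Re\frac{\Phi'}{\Phi}(x+it)=-\frac{\partial}{\partial t}\arg\Phi(x+it).$$
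This is defined away from the zeros and poles, and it turns products into sums. Let $V\ne0$ be either $\cA^\tau_\pi(P)$ or its cuspidal subspace, and let $D=\dim V$. Let $R(s)$ be the restriction of $R_{P'|P}$ to $V$. Determinants are taken with respect to orthonormal bases.

\begin{lem}\label{l2.1}
Let $t_0\in\R$, $I=[t_0-1,t_0+1]$ and $\ell=\log(N+\mu_{\pi,\tau}+|t_0|)$.

1) $\int_I\norm{R'(it)}\,dt\ll\ell$.

2) For $|x|\le A$,
$$\int_I|\theta[\det R](x,t)|\,dt\ll D\ell,\qquad\sum_{v\in S}\int_I|\theta[r_\beta(\pi_v,\cdot)](x,t)|\,dt\ll\ell .$$

3) There is a point $s_0\in[A,A+1]+it_0$ with $\log|n_\beta(\pi,s_0)^D\det R(s_0)|\ge-CD\ell$.
\end{lem}

\begin{proof}
To $\rho\in\cZ_\infty$ attach the function $e(s)=(s+\ov\rho)/(s-\rho)$ and the weight $(1+|\Re\rho|)^{-1}$. To $a\in\cZ_p$ attach $e(s)=(1-\ov az)/(z-a)$, or $e(s)=z$ if $a=\infty$, and the weight $\log p$. In each case, for $|x|\le A$,
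\begin{equation}\label{2.1}
\int_I|\theta[e](x,t)|\,dt+\int_A^{A+1}\big|\log|e(y+it_0)|\big|\,dy\ll\text{weight of }e .
\end{equation}
Indeed, the argument of a linear function varies by at most $\pi$ along a line, and by at most $2\pi$ along a circle, which $z$ traverses $O(\log p)$ times. Logarithmic singularities are integrable. Finally, for $|\Re\rho|>2A+2$ both integrands are $O(1/|\Re\rho|)$. By (c), the sum of all weights is $O(\ell)$.

The inequality of Borwein and Erd\'elyi \cite{BE} implies that a rational function which is bounded by $1$ on $i\R$ and has its poles in $\cZ_v$ has derivative at most $\sum_{\cZ_v}|e'(it)|$ at the point $it$. We apply this to the matrix coefficients of $R_v$. Since $|e'(it)|=|\theta[e](0,t)|$, we get 1).

A rational function of absolute value one on the axis is, up to a unimodular constant, the product of the functions $e$ attached to its poles. So $\det R$ is a product of the functions $e$, each occurring at most $D$ times. Hence \eqref{2.1} gives the first part of 2), and also a point $s_0$ with $\log|\det R(s_0)|\ge-CD\ell$.

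By (a), a prime $p\in S$ contributes $O(\log p)$ to the second part of 2). For $\Re y\ge-C$, the logarithmic derivative of $\Gamma(y)/\Gamma(y+\frac12)$ is a bounded function plus $O(1)$ terms $\pm(y+j/2)^{-1}$. So the real place contributes $O(1)$.

It remains to show that $\log|n_\beta(\pi,s_0)|\ge-C\ell$. For large $A$, the product over all primes of $r_\beta(\pi_p,s_0)/c_p$ has absolute value $\asymp1$. Stirling's formula takes care of the real place. Thus it suffices to prove that
\begin{equation}\label{2.2}
\log|c_p|\ge-C(1+v_p(N))\log p,\qquad p\in S.
\end{equation}
For this we may assume that $G=M_\beta$, so that $P'=\ov P$. Choose an open subgroup $K'\subset K(N)_p$ with an Iwahori factorization relative to $P$ and of index at most $p^{C(1+v_p(N))}$ in $K_p$. Choose a unit vector $v$ of $\pi_p$ fixed by $K'\cap M$. Let $\varphi$ be the section supported on $PK'$ which equals $v$ on $K'$. The unnormalized operator sends $\varphi$ to a section which equals $\vol(K'\cap U_{\ov P})v$ on $K'$. Since the normalized operator is unitary and $\norm\varphi\le1$, we obtain
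$$|r_\beta(\pi_p,it)|\ge\vol(K'\cap U_{\ov P})[K_p:K']^{-1/2}\ge p^{-C(1+v_p(N))}.$$
By (a) and Jensen's formula, the mean value of $\log|r_\beta(\pi_p,it)|$ is $\log|c_p|+O(\log p)$. This proves \eqref{2.2}.
\end{proof}

\section{Estimation of the global normalizing factors}

In this section we prove Proposition \ref{p0.3}. By Lemma \ref{l1.1} its hypothesis passes from $G$ to $M_\beta$, and the whole construction takes place in $M_\beta$. Consequently, \emph{for fixed $N$ the same function $\zeta_{\pi,\beta}$ serves for all Levi subgroups containing $M_\beta$}. We assume from now on that $G=M_\beta$, so that $P$ is maximal. We take $P$ to be standard.

\subsection{}
First let $\pi=\sigma$ be cuspidal. Fix $\tau$ with $D_{\sigma,\tau}\ne0$ and $\mu_{\sigma,\tau}\ll1+\Lambda_\sigma$. Let $V$ be the cuspidal subspace of $\cA^\tau_\sigma(P)$ and let $D=\dim V$. Write $n(s)=n_\beta(\sigma,s)$ and $\ell(t)=\log(N+\Lambda_\sigma+|t|)$.

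Let $M(w,s)$ be the non-trivial intertwining operator in the constant terms of the Eisenstein series $E(\varphi,s)$, $\varphi\in V$. We may assume that the integral defining it converges for $\Re s>A-1$. The Maass--Selberg relation \cite[\S4]{A1} computes $\norm{\Lambda^TE(\varphi,s)}^2$ for any sufficiently regular $T$, and we fix $T$ in terms of $G$ alone. Put $\Psi(s)=e^{-\kappa s}M(w,s)|_V$, with the appropriate real constant $\kappa=\kappa(T)$. The positivity of the norm says that
\begin{equation}\label{3.1}
\frac{\norm\varphi^2-\norm{\Psi(s)\varphi}^2}{2x}-\frac{\Im\langle\Psi(s)\varphi,\varphi\rangle}{y}\ge0,\qquad s=x+iy,\quad x>0,\ y\ne0 .
\end{equation}
The second term is present only if $P$ is self-associate and $w\sigma\cong\sigma$. In that case $\Psi(s)$ is an endomorphism of $V$, and $\Psi(s)^*=\Psi(\ov s)$. In all cases $\Psi$ is holomorphic and unitary on $i\R$, and
\begin{equation}\label{3.2}
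\det\Psi(s)=\epsilon\,e^{-\kappa'Ds}n(s)^D\det R(s),
\end{equation}
where $|\epsilon|=1$ and $\kappa'\in\R$ is a fixed constant.

It follows from \eqref{3.1} that
\begin{equation}\label{3.3}
\norm{\Psi(s)}\le1+2x/|y| .
\end{equation}
So the poles of $\Psi$ in the right half-plane are real and simple, and lie in $(0,A-1]$. They can occur only if the second term in \eqref{3.1} is present. Let $\nu_\sigma$ be their number. We remove them in a way that does not require a bound for $\nu_\sigma$.

\begin{lem}\label{l3.1}
There is a rational function $B$ of degree at most $2D\nu_\sigma$, real on $\R$ and of absolute value one on $i\R$, with the following properties.

1) $\Theta=B\det\Psi$ is holomorphic and bounded by $1$ for $\Re s\ge0$.

2) The zeros and poles of $B$ are real, and $\arg B$ has a branch of size $O(D)$ in each of the half-planes $\pm\Im s>0$.

3) $\log|B(s)|=O(D)$ for $\Re s\ge A$.
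\end{lem}

\begin{proof}
If $\nu_\sigma=0$, take $B=1$. Otherwise let $H$ be the residue of $\Psi$ at a pole $a>0$. It is hermitian. Put $s=a+iy$ in \eqref{3.1}, multiply by $y^2$ and let $y\to0$. We get $\langle H\varphi,\varphi\rangle\ge\norm{H\varphi}^2/2a$, so $H\ge0$.

Multiply $\Psi(x)$, $x>0$, by a real polynomial with simple zeros at its poles, and apply Rellich's theorem on analytic hermitian families. It follows that the eigenvalues of $\Psi(x)$ are given by real meromorphic functions $m_1,\dots,m_D$ on $(0,\infty)$. Their poles are simple. The residues are eigenvalues of the operators $H$, hence positive. Therefore $m_i$ has a zero between any two consecutive poles. Let $a_1<\dots<a_k$ be the poles of $m_i$, and choose zeros $z_j\in(a_j,a_{j+1})$. Put
$$B_i(s)=\prod_{j=1}^k\frac{s-a_j}{s+a_j}\ \prod_{j=1}^{k-1}\frac{s+z_j}{s-z_j},\qquad B=B_1\cdots B_D .$$
Each $m_iB_i$ is regular on $(0,\infty)$. So $\Theta$ is holomorphic for $\Re s\ge0$.

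The points $a_j$ and $z_j$ interlace. Hence for every function $\psi$ on $[0,A-1]$ with $\psi(0)=0$, the alternating sum $\sum\psi(a_j)-\sum\psi(z_j)$ is bounded by the total variation of $\psi$. For $\psi(u)=\arg\frac{s-u}{s+u}$ and $\Im s\ne0$ this variation is at most $\pi$. For $\psi(u)=\log|\frac{s-u}{s+u}|$ and $\Re s\ge A$ it is at most $2A$. This proves 2) and 3).

By \eqref{3.3}, $\norm{\Psi(s)}\ll1+|s|$ for $|y|\ge1$. The function $\log\norm\Psi$ is subharmonic for $x>A$, and averaging \eqref{3.3} over unit circles gives the same bound for $x>A+1$. Thus $\Theta$ has polynomial growth in the right half-plane. Since $|\Theta|=1$ on $i\R$, the Phragm\'en--Lindel\"of principle gives 1).
\end{proof}

So $\Theta$ is an inner function which is holomorphic on the boundary. It is therefore the product of $e^{-cs}$, $c\ge0$, and a Blaschke product. Let $\rho=b_\rho+i\gamma_\rho$ run over its zeros with $b_\rho>0$, counted with multiplicity. For $\Re s>0$,
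$$-\log|\Theta(s)|=c\Re s-\frac12\sum_\rho\log\Big(1-\frac{4b_\rho\Re s}{|s+\ov\rho|^2}\Big)\ge\Re s\,\Big(c+\sum_\rho\frac{2b_\rho}{|s+\ov\rho|^2}\Big).$$
Take for $s$ the point $s_0$ of Lemma \ref{l2.1}. By \eqref{3.2} and part 3) of Lemma \ref{l3.1} we obtain
\begin{equation}\label{3.4}
c+\sum_{b_\rho\le A}\frac{b_\rho}{1+(\gamma_\rho-t_0)^2}\ll D\,\ell(t_0),\qquad t_0\in\R .
\end{equation}
Because of the factor $b_\rho$, this does not bound the number of zeros near the axis.

Put $p_u(t)=u/(u^2+t^2)$ for $u\ne0$, and $p_0=0$. The product expansion of $\Theta$ converges on all of $\C$ away from the poles, and it gives
\begin{equation}\label{3.5}
\theta[\Theta](x,t)=c+\sum_\rho k_\rho(x,t),\qquad k_\rho(x,t)=p_{b_\rho+x}(t-\gamma_\rho)+p_{b_\rho-x}(t-\gamma_\rho).
\end{equation}
We define
$$\zeta_\sigma(x,t)=\frac1D\sum_{b_\rho\ge|x|}k_\rho(x,t).$$
This function is non-negative and continuous in $t$.

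\begin{lem}\label{l3.2}
Let $|x|\le A$.

1) If $g\in C^2(\R)$ is supported in $[t_0-1,t_0+1]$, then
$$\int_\R\big(\theta[n](x,t)-\zeta_\sigma(x,t)\big)g(t)\,dt\ll\ell(t_0)\norm g_{C^2}.$$

2) For $X\ge1$,
$$\int_{-X}^X|\theta[n](x,t)|\,dt\ll X\ell(X)+\nu_\sigma+\int_{-X-2}^{X+2}\zeta_\sigma(0,t)\,dt .$$
\end{lem}

\begin{proof}
By \eqref{3.2} and \eqref{3.5},
$$D\,\theta[n]=\sum_\rho k_\rho-\theta[B]+\big(c-\kappa'D-\theta[\det R]\big).$$
By \eqref{3.4} and Lemma \ref{l2.1}, the expression in parentheses has $L^1$-norm $O(D\ell(t_0))$ on $[t_0-1,t_0+1]$. It is therefore harmless in both parts.

1) Integrate by parts on $t>0$ and on $t<0$, and use part 2) of Lemma \ref{l3.1}. This gives $\int\theta[B]g\,dt\ll D\norm g_{C^1}$.

It remains to consider the zeros with $b_\rho<|x|$. For these,
$$k_\rho(x,t)=\int_{|x|-b_\rho}^{|x|+b_\rho}\partial_up_u(t-\gamma_\rho)\,du .$$
For $u>0$ the function $\partial_up_u(t)$ is even in $t$, has integral zero, and is bounded in absolute value by $t^{-2}$. Hence
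$$\Big|\int_\R g(t)\,\partial_up_u(t-\gamma)\,dt\Big|\le\int_0^\infty|g(\gamma+t)+g(\gamma-t)-2g(\gamma)|\,\frac{dt}{t^2}\ll\frac{\norm g_{C^2}}{1+(\gamma-t_0)^2}.$$
The integration over $u$ produces the factor $2b_\rho$. By \eqref{3.4} these zeros contribute $O(D\ell(t_0)\norm g_{C^2})$ in total.

2) The $L^1$-norm of $\theta[B](x,\cdot)$ is $O(\deg B)=O(D\nu_\sigma)$. With $b=b_\rho$ and $y=t-\gamma_\rho$ we have
$$k_\rho(x,t)=\frac{2b\,(b^2-x^2+y^2)}{((b+x)^2+y^2)((b-x)^2+y^2)}.$$
If $b\ge A+1$ or $|\gamma_\rho|\ge X+1$, it follows that $|k_\rho(x,t)|\ll k_\rho(0,t)$ for $|t|\le X$. For the other zeros, $\int_\R|k_\rho(x,t)|\,dt\le2\pi\ll\int_{-X-2}^{X+2}k_\rho(0,t)\,dt$.
\end{proof}

At each real pole of $\Psi$ in the right half-plane some $E(\varphi,s)$ has a non-zero square integrable residue. These residues are eigenfunctions of $\Delta$, with distinct eigenvalues less than $\mu_{\sigma,\tau}$. Hence
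\begin{equation}\label{3.6}
\nu_\sigma\le\sum_{\pi'\in\Pi_{\di}(G(\A)^1),\ \mu_{\pi',\tau}\le\mu_{\sigma,\tau}}D_{\pi',\tau}.
\end{equation}

\subsection{}
{\it Proof of Proposition \ref{p0.3}:}
By Langlands' construction of the discrete spectrum \cite{La}, \cite[Chapters V, VI]{MW}, $\pi$ is a subquotient of a representation induced from $\sigma_\eta$. Here $\sigma$ is a cuspidal representation of $M_1(\A)^1$ for some $M_1\subset M$, and $\eta$ lies in a fixed bounded subset of the real vector space $(\af_{M_1}^M)^*$. If $\pi$ is cuspidal, we take $M_1=M$ and $\sigma=\pi$. The space $\cA^2_\sigma$ has non-zero $K(N)$-fixed vectors, and $\Lambda_\sigma\ll1+\Lambda_\pi$.

Let $\alpha$ run over the roots in $\Sigma_{M_1}$ which occur in $U_P$. Let $\varpi\in(\af_M^G)^*$ satisfy $\varpi(\beta^\vee)=1$, and put $a_\alpha=\varpi(\alpha^\vee)>0$ and $x_\alpha=\eta(\alpha^\vee)$. We may assume that $|x_\alpha|\le A$. For $p\notin S$ the Gindikin--Karpelevich formula gives $r_\beta(\pi_p,s)=\prod_\alpha r_\alpha(\sigma_p,x_\alpha+a_\alpha s)$. Therefore
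$$n_\beta(\pi,s)=\prod_\alpha n_\alpha(\sigma,x_\alpha+a_\alpha s)\cdot\prod_{v\in S}\frac{r_\beta(\pi_v,s)}{\prod_\alpha r_\alpha(\sigma_v,x_\alpha+a_\alpha s)} .$$
By part 2) of Lemma \ref{l2.1},
\begin{equation}\label{3.7}
\int_{t_0-1}^{t_0+1}\Big|\theta_{\pi,\beta}(t)-\sum_\alpha a_\alpha\,\theta[n_\alpha(\sigma,\cdot)](x_\alpha,a_\alpha t)\Big|\,dt\ll\log(N+\Lambda_\pi+|t_0|).
\end{equation}
Let $\zeta_\sigma^\alpha(x,t)$ be the function constructed in \S3.1 for $\sigma$ and the root $\alpha$, in the group $(M_1)_\alpha$. Put
$$\zeta_{\pi,\beta}(t)=\sum_\alpha a_\alpha\,\zeta^\alpha_\sigma(x_\alpha,a_\alpha t).$$
The proposition follows from \eqref{3.7} and part 1) of Lemma \ref{l3.2}, after a change of variables and a partition of unity.
\hfill$\Box$

Note that $\zeta_{\sigma,\alpha}(t)=\zeta_\sigma^\alpha(0,t)$ for cuspidal $\sigma$.

\section{Estimation of the geometric side}

Let $e_N$ be the characteristic function of $K(N)$ divided by its volume. Put $v_G=\vol(G(\Q)\ba G(\A)^1)$ and
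$$\mathcal E(y)=y^{-1}\log^ry .$$

\begin{lem}\label{l4.1}
There is $\varepsilon>0$ with the following property. Let $X\ge1$ and $b>0$. Let $f_\infty\in C_c^\infty(G(\R)^1)$ be supported within distance $\varepsilon/X$ of $K_\infty$, and suppose that $|f_\infty*Z|\le C_Z\,bX^{\deg Z}$ for all $Z$. Then $f=f_\infty\otimes e_N$ satisfies
$$J(f)=v_Gf(1)+O\big(V_N\,b\,\mathcal E(NX)\big),$$
where the implied constant also depends on finitely many of the $C_Z$.
\end{lem}

\begin{proof}
Recall that $J(f)$ is the value at a fixed point $T_0$ of a polynomial $J^T(f)$ of degree at most $r$ in $T\in\af_{M_0}^G$. Let $\delta(T)$ be the minimum of the simple roots at $T$, and let $G_{\le T}$ be Arthur's truncation of $G(\Q)\ba G(\A)^1$. Finis and Lapid \cite{FL1} proved that for $\delta(T)\ge C$,
\begin{equation}\label{4.1}
\Big|J^T(f)-\int_{G_{\le T}}\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma x)\,dx\Big|\ll N^C\norm f_C\,(1+\norm T)^Ce^{-\delta(T)}.
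\end{equation}

Suppose that $f(x^{-1}\gamma x)\ne0$, and let $u=x_\infty^{-1}\gamma x_\infty$. Choose a $K_\infty$-invariant inner product on $\R^h$. The singular values of $u$ are $e^{y_j}$ with $y_j=O(\varepsilon/X)$. In particular, for small $\varepsilon$ the eigenvalues of $\gamma$ have absolute value less than $2$. The matrix $(\gamma-1)/N$ has an integral characteristic polynomial. Since $N\ge3$, all its roots have absolute value less than $1$, and so they vanish. Thus $\gamma$ is unipotent. It follows that $\tr u=h$ and $\sum y_j=0$. In the Hilbert--Schmidt norm we get
\begin{equation}\label{4.2}
\norm{u-1}^2=\sum_j(e^{2y_j}-1)\ll\varepsilon^2/X^2 .
\end{equation}

By reduction theory we may take $x=e^Hx'$, with $H$ in the closed positive chamber of $\af_{M_0}^G$ and $x'$ in a fixed compact set. Then $Y=\log\gamma$ lies in $N\gf_\Z$, where $\gf_\Z$ is a fixed lattice in the Lie algebra which is spanned by weight vectors for $\af_{M_0}$. By \eqref{4.2}, the component of $Y$ of weight $\alpha$ is $O(\varepsilon e^{\alpha(H)}/X)$. For small $\varepsilon$ it vanishes unless $\alpha$ is a positive root. Hence the number of $\gamma\ne1$ which contribute is at most
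$$\prod_{\alpha>0}\Big(1+\frac{e^{\alpha(H)}}{NX}\Big)^{\dim\gf_\alpha}-1\ll\frac{e^{2\rho_0(H)}}{NX},$$
where $2\rho_0$ is the sum of the positive roots with multiplicities. The measure on the Siegel set is $O(e^{-2\rho_0(H)})\,dH$, and $\norm H\ll1+\norm T$ on $G_{\le T}$. So the elements $\gamma\ne1$ contribute $O(V_Nb(1+\norm T)^r/NX)$ to the integral in \eqref{4.1}. The identity contributes $(v_G+O(e^{-\delta(T)/C}))f(1)$.

Fix a closed ball $\mathcal B$ inside the open positive chamber, and let $T\in C_1\log(NX)\,\mathcal B$ with a large constant $C_1$. Since $\norm f_C\ll bX^C$, we obtain
$$J^T(f)-v_Gf(1)\ll V_N\,b\,\mathcal E(NX).$$
The left hand side is a polynomial of degree at most $r$ in $T/(C_1\log NX)$. All norms on the space of such polynomials are equivalent, so the bound also holds at $T=T_0$.
\end{proof}

\section{Proof of the main results}

We begin by localizing the terms of \eqref{0.1}. Fix $\omega=(M,L,P,w)$. Choose a smooth partition of unity $\sum_\xi\chi(\lambda-\xi)=1$ on $i(\af_L^G)^*$, where $\xi$ runs over a lattice, $\chi\ge0$, and all $|t_\beta|\le1$ on the support of $\chi$. For $f\in\cC_N$ put
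$$I(\pi,\tau,\xi)=\int\chi(\lambda-\xi)\tr\big(T_{\omega,\pi}(\lambda,f)\Pi_\tau\big)\,d\lambda .$$
By \cite{FLM1} the sum over $\pi,\tau,\xi$ converges absolutely, and the sum over $\tau,\xi$ is the integral in \eqref{0.1}. Assume that $\norm f_{0,2r}<\infty$. Let $b(\pi,\tau,\xi)$ be the maximum of the operator norms of the $\lambda$-derivatives of order $\le2r$ of $\rho_\pi(P',\lambda,f)\Pi_\tau$, taken over $P'\in\cP(M)$ and $\lambda\in\xi+\operatorname{supp}\chi$.

We call $F\subset\Sigma_P$ \emph{free} if the forms $t_\beta$, $\beta\in F$, are linearly independent on $i(\af_L^G)^*$. For such $F$ we have
\begin{equation}\label{5.1}
0\le a_L-|F|\le a_M-|F|=a_{M_F}.
\end{equation}
In particular, $M_F=G$ implies that $L=M$, $w=1$ and $|F|=a_M$. Put
$$W_F(\pi,\tau,\xi)=D_{\pi,\tau}\,\log^{a_L-|F|}(N+\mu_{\pi,\tau}+\norm\xi)\prod_{\beta\in F}\int_{|t-t_\beta(\xi)|\le1}\zeta_{\pi,\beta}(t)\,dt .$$

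\begin{lem}\label{l5.1}
We can write $I(\pi,\tau,\xi)=\sum_FI_F(\pi,\tau,\xi)$, where $F$ runs over the free sets, so that $|I_F|\ll b\,W_F$. If $M_F=G$, then
$$I_F(\pi,\tau,\xi)=v_F\int\chi(\lambda-\xi)\prod_{\beta\in F}\zeta_{\pi,\beta}(t_\beta(\lambda))\,\tr\big(\rho_\pi(P,\lambda,f)\Pi_\tau\big)\,d\lambda$$
with a constant $v_F>0$.
\end{lem}

\begin{proof}
We may assume that $w\pi\cong\pi$, since otherwise the trace vanishes. As $w\lambda=\lambda$, the functional equations and the choice of $P_2$ in (F2) give
$$M_{P_2|P}(\lambda)M_{P|P}(w,\lambda)M_{P_2|P}(\lambda)^{-1}=M_{P_2|P_2}(w,\lambda)=M_{P_2|P_2}(w,0).$$
So the contribution of \eqref{1.4} to $I$ is
$$\int\prod_{\beta\in F_1}\theta_{\pi,\beta}(t_\beta)\cdot\chi(\lambda-\xi)\tr\big(\cR(u)M_{P_2|P_2}(w,0)\rho_\pi(P_2,\lambda,f)\Pi_\tau\big)\,d\lambda .$$
Here $u$ is the restriction of $\lambda$ to $\af_L^{L_2}$. Together with the $t_\beta$, $\beta\in F_1$, it forms a system of linear coordinates. Since $\cR$ does not depend on these $t_\beta$, all their derivatives of order $\le2r$ of the factor $\chi\tr(\cdots)$ are $O(D_{\pi,\tau}\,b\,\norm{\cR(u)\Pi_\tau})$.

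Write $\theta_{\pi,\beta}=\zeta_{\pi,\beta}+(\theta_{\pi,\beta}-\zeta_{\pi,\beta})$ and expand the product. Let $I_F$ be the sum of all terms in which $\zeta_{\pi,\beta}$ is chosen exactly for $\beta\in F$. Put $\ell=\log(N+\mu_{\pi,\tau}+\norm\xi)$. We apply Proposition \ref{p0.3} successively to the variables $t_\beta$, $\beta\in F_1\setminus F$, and each application gives a factor $O(\ell)$. In the remaining variables we take absolute values. By (F1) and part 1) of Lemma \ref{l2.1}, the integral of $\norm{\cR(u)\Pi_\tau}$ over the relevant range is $O(\ell^{a_L-|F_1|})$. This proves the bound. If $M_F=G$, then $F_1=F$ and $L_1=G$, and the formula follows from the last statement in (F2).
\end{proof}

The next proposition is the central estimate. For $F=\emptyset$ and $M=G$ it counts the discrete spectrum.

\begin{prop}\label{p5.2}
Let $F\subset\Sigma_M$ be linearly independent, possibly empty. For all $N\ge3$, $X\ge1$ and all $\tau$,
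$$\sum_{\mu_{\pi,\tau}\le X^2}D_{\pi,\tau}\prod_{\beta\in F}\int_{-X}^X\zeta_{\pi,\beta}(t)\,dt\ll V_N\,d_\tau^2\,X^{d_0-a_{M_F}}(NX)^{-u_{M_F}},$$
where $\pi$ runs over $\Pi_{\di}(M(\A)^1)$.
\end{prop}

\begin{proof}
We may assume by induction that the proposition holds for all proper Levi subgroups of $G$.

\noindent{\bf Case 1:} $M_F\ne G$.

Apply Lemma \ref{l1.1} with $L=M_F$, and then the induction hypothesis to each type $\tau'$. The functions $\zeta_{\pi,\beta}$, $\beta\in F$, are the same for $G$ and for $M_F$. So the left hand side is
$$\ll V_Nd_\tau N^{-u_{M_F}}\sum_{\tau'}[\tau:\tau']\,d_{\tau'}X^{d_0^{M_F}}=V_Nd_\tau^2N^{-u_{M_F}}X^{d_0^{M_F}}.$$
By \eqref{1.1} this is the assertion.

We record a consequence. Let $F$ be free for some $\omega$. For given $(t_\beta)_{\beta\in F}$ there are $O(X^{a_L-|F|})$ lattice points $\xi$ with $\norm\xi\le X$ and $|t_\beta-t_\beta(\xi)|\le1$ for all $\beta\in F$. By \eqref{5.1}, the assertion of the proposition for $F$ therefore implies
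\begin{equation}\label{5.2}
\sum_{\mu_{\pi,\tau}+\norm\xi^2\le X^2}W_F(\pi,\tau,\xi)\ll V_Nd_\tau^2X^{d_0}\cdot\begin{cases}\mathcal E(NX),&M_F\ne G,\\ 1,&M_F=G,\end{cases}
\end{equation}
where the sum is over $\pi$ and $\xi$. At this point \eqref{5.2} is proved for $M_F\ne G$.

\noindent{\bf Case 2:} $M_F=G$.

Let $\phi\ge0$ be an even Schwartz function on $\R$ with compactly supported Fourier transform, such that $\phi\ge1$ on $[-1,1]$. In the rest of the proof constants may depend on $\phi$. Let $k_X$ be the convolution kernel of $\phi(\sqrt\Delta/X)$ on $G(\R)^1$. By finite propagation speed and elliptic estimates \cite{CGT}, it is supported within distance $O(1/X)$ of the identity, and $|k_X*Z|\ll_ZX^{d+\deg Z}$. It is invariant under conjugation by $K_\infty$, and it acts in every unitary representation as $\phi(\sqrt\Delta/X)$.

Let $f_\infty$ be the convolution of $k_X$ with the idempotent $d_\tau\ov{\tr\tau}$ on $K_\infty$, and let $f=f_\infty\otimes e_N$. A ball of radius $O(1/X)$ meets a coset of $K_\infty$ in a set of measure $O(X^{d_0-d})$. Hence
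$$|f_\infty*Z|\ll_Zd_\tau^2X^{d_0+\deg Z}.$$
For $X\ge C$ we can apply Lemma \ref{l4.1}, with $X/C$ in place of $X$. We get
\begin{equation}\label{5.3}
J(f)=v_Gf(1)+O\big(V_Nd_\tau^2X^{d_0}\mathcal E(NX)\big),\qquad f(1)\ll V_Nd_\tau^2X^{d_0}.
\end{equation}

On the spectral side, \eqref{1.2} gives
$$\rho_\pi(P,\lambda,f)=\phi_\pi(\lambda)\Pi_\tau,\qquad\phi_\pi(\lambda)=\phi\Big(X^{-1}\sqrt{\mu_{\pi,\tau}+\norm\lambda^2}\Big).$$
Since $\phi$ is even, it follows that $b(\pi,\tau,\xi)\ll_k(1+(\mu_{\pi,\tau}+\norm\xi^2)/X^2)^{-k}$ for every $k$. Apply \eqref{5.2} with $2^jX$ in place of $X$ and sum over $j\ge0$. We find that the terms $I_F$ with $M_F\ne G$ are absolutely summable, with total $O(V_Nd_\tau^2X^{d_0}\mathcal E(NX))$. By Lemma \ref{l5.1} all other terms are non-negative. Comparing with \eqref{5.3}, we obtain
\begin{multline}\label{5.4}
\sum_{M,P,F}c_{P,F}\sum_\pi D_{\pi,\tau}\int_{i(\af_M^G)^*}\phi_\pi(\lambda)\prod_{\beta\in F}\zeta_{\pi,\beta}(t_\beta(\lambda))\,d\lambda\\
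=v_Gf(1)+O\big(V_Nd_\tau^2X^{d_0}\mathcal E(NX)\big).
\end{multline}
Here $P\in\cP(M)$, the set $F\subset\Sigma_P$ runs over the bases of $(\af_M^G)^*$, and $c_{P,F}>0$. The term with $M=G$ is $\tr R_{\di}(f)$.

Every linearly independent set of roots lies in some $\Sigma_P$. The right hand side of \eqref{5.4} is $O(V_Nd_\tau^2X^{d_0})$, and $\phi_\pi(\lambda)\ge1$ if $\mu_{\pi,\tau}+\norm\lambda^2\le X^2$. Keeping a single triple $(M,P,F)$ and replacing $X$ by $CX$, we get the assertion.
\end{proof}

\noindent
{\it Proof of Corollary \ref{c0.2}:}
We have $d_\tau\cN(X;N,\tau)=\sum_{\mu_{\pi,\tau}\le X^2}D_{\pi,\tau}$, where $\pi$ runs over $\Pi_{\di}(G(\A)^1)$. So the first assertion is Proposition \ref{p5.2} for $M=G$. Now fix $N$, $\tau$ and $\phi$. By \eqref{5.4},
$$d_\tau\cN(X;N,\tau)\le\tr R_{\di}(f)\le\vol(Y_N)f_\infty(1)+o(X^{d_0}).$$
Here the Haar measure on $G(\R)^1$ is normalized by the Riemannian measure on $G(\R)^1/K_\infty$. The local Weyl law for the homogeneous bundle on this symmetric space gives
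$$f_\infty(1)\sim d_\tau^2\Big(\frac X{2\pi}\Big)^{d_0}\int_{\R^{d_0}}\phi(|y|)\,dy .$$
The infimum of the last integral over all admissible $\phi$ is the volume of the unit ball.
\hfill$\Box$

\noindent
{\it Proof of Theorem \ref{th0.1}:}
Write $\rho=\rho_\pi(P,\lambda)$ and $\mu=\mu_{\pi,\tau}+\norm\lambda^2$. We claim that
\begin{equation}\label{5.5}
\norm{\partial_\lambda^\alpha\rho(f)\Pi_\tau}\ll_{k,\alpha}(1+\mu)^{-k/2}\norm f_{k,|\alpha|}.
\end{equation}
For $k=0$ this follows from $\norm{\partial^\alpha_\lambda\rho(g)}\ll(1+\log\norm g)^{|\alpha|}$. On the range of $\Pi_\tau$ we have
$$(1+\mu)\rho(f)=\rho(f*(1+\Delta))=\rho(f)-\sum_i\rho(f*Y_i)\rho(Y_i).$$
Moreover $\norm{\rho(Y_i)\Pi_\tau}\le\mu^{1/2}$, and $\rho(Y_i)$ is affine in $\lambda$ with bounded linear part. We use the first identity $\lfloor k/2\rfloor$ times, and the second once if $k$ is odd. This gives \eqref{5.5}.

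\noindent{\bf Part 2).}
The estimate \eqref{5.2} is now known for all free $F$. We sum it over $\tau$, using \eqref{1.2} and \eqref{1.3}. The sum of $W_F$ over all $(\pi,\tau,\xi)$ with $\mu_{\pi,\tau}+\norm\xi^2\le X^2$ is then $O(V_NX^d)$. By Lemma \ref{l5.1} and \eqref{5.5} with $k=d+1$,
$$|J|(f)\le\sum_\omega\sum_{\pi,\tau,\xi}|I(\pi,\tau,\xi)|\ll V_N\norm f_{d+1,2r}\sum_{j\ge0}2^{jd}\,2^{-j(d+1)}.$$
For $M=G$ no derivatives in $\lambda$ occur. The same argument therefore bounds
$$\norm{R_{\di}(f)}_{\tr}\le\sum_{\pi,\tau}D_{\pi,\tau}\norm{\rho(f)\Pi_\tau}$$
by $CV_N\norm f_{d+1}$.

\noindent{\bf Parts 1) and 3).}
Let $M\ne G$. Proposition \ref{p5.2} with $F=\emptyset$ and \eqref{1.3} give
\begin{equation}\label{5.6}
\sum_{\pi,\tau:\ \mu_{\pi,\tau}\le X^2}D_{\pi,\tau}\ll V_NX^{d-a_M}(NX)^{-u_M}.
\end{equation}
Suppose that $W(X)\ge X\log(NX)$ satisfies
$$\int_{-CX}^{CX}|\theta_{\pi,\beta}(t)|\,dt\ll W(X)$$
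for all $\beta$ and all $\pi$ which contribute to \eqref{5.6}. By (F1) and part 1) of Lemma \ref{l2.1}, the integral of $\norm{\mM_L(P,\lambda)\Pi_\tau}$ over $\norm\lambda\le X$ is then $O(W(X)^{a_L})$. The operator $M_{P|P}(w,\lambda)$ maps $\cA^\tau_\pi(P)$ unitarily onto $\cA^\tau_{w\pi}(P)$, and $\mu_{w\pi,\tau}=\mu_{\pi,\tau}$. By \eqref{5.5} and \eqref{5.6}, the contribution of $\omega$ to $\norm J(f)$ is therefore
\begin{equation}\label{5.7}
\ll V_N\norm f_k\sum_{X=1,2,4,\dots}X^{d-a_M-k}(NX)^{-u_M}W(X)^{a_L}.
\end{equation}

Property (TWN+) \cite{FL2} implies that $\int_{t_0}^{t_0+1}|\theta_{\pi,\beta}(t)|\,dt\ll\log(N+\Lambda_\pi+|t_0|)$. For $\GL_n$ it is proved in \cite[Proposition 5.5]{FLM2}. In this case we can take $W(X)=X\log(NX)$. Since $a_L\le a_M$ and $u_M\ge1$, the estimate \eqref{5.7} with $k=d+1$ proves 3).

For general $G$ we use \eqref{3.7} and part 2) of Lemma \ref{l3.2}. They bound the integral of $|\theta_{\pi,\beta}|$ by $X\log(NX)$ and a bounded number of terms
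$$\nu_\sigma+\int_{-C'X}^{C'X}\zeta_{\sigma,\alpha}(t)\,dt,$$
where $\sigma$ is cuspidal and $\Lambda_\sigma\ll X^2$. We apply Proposition \ref{p5.2} to the group $(M_1)_\alpha$ and the type chosen in \S3.1. Taking $F=\emptyset$ and using \eqref{3.6} bounds the first summand, and taking $F=\{\alpha\}$ bounds the second. By \eqref{1.3} both are $O(V_NX^d)$. Also $V_N\gg N$, because $G$ has a proper parabolic subgroup. So we can take $W(X)=CV_NX^d$. Since $a_L\le r$, the estimate \eqref{5.7} with $k=(r+1)d+1$ proves 1).
\hfill$\Box$

\noindent{\bf Remark.}
Under (TWN+), \eqref{5.7} bounds the contribution of $M\neq G$ to $\norm J(f)$ by
$$CV_NN^{-u_M}(\log N)^{a_M}\norm f_{d-u_M+1}.$$
For general $G$ our argument does not show that the continuous spectrum is of lower order than the discrete one. Nor does it give 3) for all $G$, because Proposition \ref{p0.3} controls $\theta_{\pi,\beta}-\zeta_{\pi,\beta}$ only as a distribution and not in $L^1$.

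\noindent{\bf Example.}
Fix a smooth function $\psi$ on the Lie algebra of $G(\R)^1$ with small support and $\psi(0)=1$. Put $f_\infty(\exp Y)=X^d\psi(XY)$ and $f=f_\infty\otimes e_N$. Then $\norm f_{k,j}\ll X^k$. On the other hand, Lemma \ref{l4.1} gives
$$\norm J(f)\ge|J|(f)\gg|J(f)|\gg V_NX^d$$
as soon as $NX$ is large. Letting $X\to\infty$, we see that for no $G$ and no $N$ can $|J|(f)$ be bounded using fewer than $d$ derivatives. Letting $N\to\infty$, we see that the factor $V_N$ is necessary, however many derivatives are allowed. The case of exactly $d$ derivatives remains open.
\hfill$\Box$

\end{document}
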